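\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcounter{prot}
\newenvironment{protocol}[1]{\refstepcounter{prot}\begin{framed}\begin{center}\textbf{Protocol \theprot: #1}\end{center}}{\end{framed}}
\newcommand{\ECC}{\mathsf{ECC}}
\newcommand{\Mark}{\mathsf{Mark}}
\newcommand{\Sep}{\mathsf{Sep}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Zq}{\mathbb{Z}_q}
\newcommand{\F}{\mathbb{F}}

\title{Interactive Error-Correcting Codes with Optimal Erasure Resilience}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
An interactive error-correcting code (iECC) is a two-way protocol by which Alice conveys a $k$-bit message to Bob while an adversary corrupts a fraction of the \emph{total} communication. Gupta, Kalai and Zhang (STOC 2022) showed that binary iECCs can tolerate a $\frac35-\epsilon$ fraction of erasures, compared with $\frac12$ for ordinary codes, and that none can tolerate $\frac23$. With positive rate, the best known resilience has been $\frac6{11}-\epsilon$.

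\smallskip
We close both gaps. For every $\epsilon>0$ we construct a deterministic binary iECC that tolerates a $\frac23-\epsilon$ fraction of erasures, has length $O_\epsilon(k)$, and runs in polynomial time and $O_\epsilon(\log^* k)$ rounds. More generally, the optimal erasure resilience over an alphabet of size $q$ is $\frac{q}{q+1}$, and it is attained with the same parameters.

\smallskip
We first give a short protocol with optimal resilience but enormous length, in which Bob echoes Alice and counts how often she contradicts him. We then shrink the input of this protocol to a constant number of bits by iterating the technique of list decoding followed by separating indices, which Gupta, Guruswami and Zhang used for codes with noiseless feedback.
\end{abstract}

\tableofcontents

\section{Introduction}

Alice holds a message $x\in\bits^k$ and wants Bob to learn it, but an adversary may erase some fraction of the bits that are sent. If only Alice speaks, her transmission is an error-correcting code, and the largest tolerable fraction is $\frac12$. In an \emph{interactive error-correcting code} (iECC)~\cite{GKZ22}, the two parties take turns according to a fixed schedule. Bob has no input, so his bits serve only as feedback. The adversary may erase them too, and they count towards the total from which her budget is computed.

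Feedback of this kind comes at a price, since every bit that Bob sends enlarges the budget available for attacking Alice. Gupta, Kalai and Zhang~\cite{GKZ22} showed that it helps nonetheless. Their work leaves two basic questions:
\begin{enumerate}[itemsep=0ex]
\item What is the largest fraction of erasures that a binary iECC can tolerate?
\item How much of this resilience can be kept at \emph{positive rate}, that is, with length $O(k)$?
\end{enumerate}

\noindent\textbf{How many erasures?}
The protocol of~\cite{GKZ22} tolerates a $\frac35-\epsilon$ fraction of erasures and has length $O_\epsilon(k^2)$. The same paper proves an upper bound of $\frac23$. That bound is explained by two attacks: the adversary can erase all of Alice's bits, or she can erase all of Bob's bits and about half of Alice's. We show that the upper bound is the truth.

\medskip\noindent\textbf{At what rate?}
Gupta and Zhang~\cite{GZ23} constructed an iECC of positive rate with resilience $\frac6{11}-\epsilon$, and left open whether positive rate is possible at $\frac35-\epsilon$. We show that positive rate costs nothing in resilience.

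\subsection{Our Results}

Our main result answers both questions. A subscript on $O(\cdot)$ lists the parameters on which the hidden constant may depend.

\begin{theorem}\label{thm:binary}
For every fixed $\epsilon>0$, there is a deterministic binary iECC that is resilient to a $\frac23-\epsilon$ fraction of erasures. It has length $O_\epsilon(k)$, uses $O_\epsilon(\log^*k)$ rounds, and both parties run in time polynomial in $k$.
\end{theorem}

The construction works over every alphabet, and we prove it in that generality. Theorem~\ref{thm:binary} is the case $q=2$ of the following.

\begin{theorem}\label{thm:qary}
For every fixed $q\ge2$ and $\epsilon>0$, there is a deterministic $q$-ary iECC that is resilient to a $\frac q{q+1}-\epsilon$ fraction of erasures, with length $O_{q,\epsilon}(k)$, $O_{q,\epsilon}(\log^*k)$ rounds and polynomial running time. No $q$-ary iECC of any length is resilient to a $\frac q{q+1}+\epsilon$ fraction of erasures.
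\end{theorem}

The threshold without interaction is $\frac{q-1}{q}$, so interaction is worth exactly one extra letter of the alphabet. Our contribution is the construction. The impossibility statement is the bound of~\cite{GKZ22} with $q$ in place of $2$, and Appendix~\ref{app:upper} includes its proof.

We have not optimized the rate, which is doubly exponentially small in a power of $q/\epsilon$. The degree of the polynomial running time also depends on $q$ and $\epsilon$. We do not know whether the number of rounds can be made independent of $k$.

\subsection{Related Works}

\subsubsection{Interactive Error-Correcting Codes}

Haeupler, Kamath and Velingker~\cite{HKV15} asked whether corruptible feedback can improve resilience. Wang, Qin and Chang~\cite{WQC17} studied a version with separate budgets for the two directions. The works closest to ours are the erasure protocols of~\cite{GKZ22,GZ23}. In both, Bob narrows $x$ down to two options and steers Alice towards an index at which they differ, signaling through changes in his messages. We also signal through changes. From~\cite{GZ23} we borrow the device of using a different piece of an encoding of $x$ in each part of the protocol.

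For bit flips, the optimal resilience is known to lie between $\frac14+10^{-5}$~\cite{EKSZ22} and $\frac{13}{47}$~\cite{GZ23}. We do not address that question. In interactive coding~\cite{Sch96}, both parties have inputs and the adversary can silence whoever speaks less. The optimal binary erasure resilience there is $\frac12$~\cite{GZ22}.

\subsubsection{Codes with Noiseless Feedback}

In Berlekamp's model~\cite{Ber64}, feedback is incorruptible and is not counted in the length. Braverman et al.~\cite{BEKSZ25} determined the erasure resilience in this model for each number of feedback rounds. Gupta, Guruswami and Zhang~\cite{GGZ23} showed that $O_\epsilon(\log k)$ bits of such feedback suffice to come within $\epsilon$ of the optimal resilience. Their key step is that Bob list-decodes to a constant number of options and sends a few indices that tell the options apart. The parties can then work on a game of constant size.

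The results of~\cite{GGZ23} concern only noiseless feedback, where Alice knows exactly which indices Bob sent. We carry this step over to a setting where she has at best a list of possibilities for them, and it is the source of our positive rate.

\subsubsection{Other Sources of Ideas}

Repeatedly replacing a string by a few (index, bit) pairs is the deterministic coin tossing of Cole and Vishkin~\cite{CV86}, extended to bounded-degree graphs in~\cite{GPS88}. Encoding a value by a frequency of oscillation, with widely separated frequencies, is familiar from work on common subsequences and deletion codes~\cite{BM14,BGH17}. Our side channel is an instance of the channel that reveals one symbol that was \emph{not} sent, whose zero-error list decoding was studied by Elias~\cite{Eli88}.

\section{Technical Overview}

We describe the binary case and ignore terms of order $\epsilon$. To meet the upper bound, Alice must speak twice as much as Bob. Suppose that a fraction $\alpha$ of her bits and a fraction $\beta$ of his get through. Then Bob has to learn $x$ whenever
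\[
2\alpha+\beta>1 .
\]
In particular, he must succeed when he hears almost nothing. This is out of reach for the earlier protocols, which rely on a quarter of Alice's bits surviving so that Bob's list has size two.

\subsection{The Echo Game}

Let Bob always repeat the last bit he heard, and let Alice try to \emph{surprise} him, that is, to make him hear the other bit. Until she hears from Bob, she alternates between $0$ and $1$. Once she hears his bit, she sends its complement.

To prevent a surprise, the adversary must erase all of Bob's bits and half of Alice's in the first stage, and all of Alice's bits in the second. These are precisely the two attacks behind the upper bound. So Alice can force a surprise in any stretch of time in which $2\alpha+\beta>1$.

Alice cannot tell how many of her attempts succeed, but she does not need to. If she makes $N$ attempts, the number of surprises is $O_\epsilon(N)$, and it is $\Omega_\epsilon(N)$ when the adversary keeps to her budget. She therefore encodes a \emph{level} $z$ by making $K^z$ attempts, for a large constant $K$. Bob's estimate of $z$ is never too high, and it is exact when $2\alpha+\beta>1$. Taking $z=x$ already gives resilience $\frac23$, with length doubly exponential in $k$.

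\subsection{Achieving Positive Rate}

For linear length, we play $O_\epsilon(k)$ echo games, each with a constant number of levels. The high-order part of Alice's level is a short \emph{name}. Suppose that every input Bob cannot rule out comes with a name different from Alice's. One game with an exact estimate eliminates all smaller names, and her own name is never eliminated. Bob can then output the surviving input with the smallest name. Three issues remain.

\medskip\noindent\textbf{Choosing names.}
Following~\cite{GGZ23}, Bob list-decodes and sends indices that separate his options. Alice list-decodes this message, and records her own bit at every index on her list. Her record differs from the record of every competing option, whatever that option may have heard, because records contain only true statements about their owners. This replaces $k$ bits by about $\log k$ bits. Applying the same step to the records, about $\log^*k$ times, gives a name of constant length. Records are only ever appended to, so once two names differ, their order never changes.

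\medskip\noindent\textbf{Finding room for these messages.}
We cannot set aside time for this exchange, since the adversary would erase it. Instead, each bit of an echo game is sent as a long block of copies with one position flipped. Three surviving symbols reveal the bit, and they also reveal a position that was \emph{not} flipped. The flipped positions spell out a codeword, which can be list-decoded from such exclusions in any constant fraction of the blocks.

\medskip\noindent\textbf{If Alice hears nothing.}
Names cannot be separated without feedback. However, in that case $\alpha>\frac12$, so Bob can see for himself that many of his estimates are exact. The low-order part of each level is a symbol of a high-distance encoding of $x$, and these exact estimates determine $x$.

\section{Preliminaries and Definitions}

\paragraph{Notation.}
We write $[N]=\{1,\dots,N\}$, $v[i]$ for the $i$'th symbol of $v$, and $v\|w$ for concatenation. Logarithms are to base $2$, and $\log^*k$ is the number of applications of $\log$ needed to bring $k$ down to at most $1$. Throughout, we fix integers $q\ge2$ and $m\ge 10$ and set $\delta=1/m$. From now on, a \emph{constant} may depend on $q$ and $m$ but not on $k$, and the same goes for $O(\cdot)$, $\Theta(\cdot)$ and the degrees of polynomial running times.

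\subsection{Interactive Error-Correcting Codes}

\begin{definition}[iECC~\cite{GKZ22}]
A \emph{$q$-ary iECC} is a family of two-party protocols, one for each $k$, in which Alice has an input $x\in\bits^k$, the parties exchange symbols of $\Zq$, and Bob outputs a guess for $x$. The total number of symbols, called the \emph{length}, and the sender of each symbol are fixed in advance. A \emph{round} is a maximal interval of symbols with the same sender.

The iECC is \emph{resilient to a fraction $\rho$ of erasures} if, for all sufficiently large $k$ and all $x$, Bob outputs $x$ whenever at most a fraction $\rho$ of all the symbols are replaced by $\bot$. A sender is not told which symbols were erased.
\end{definition}

Our protocols are deterministic, and the guarantees hold for every erasure pattern within the budget.

\subsection{Error-Correcting Codes}

We use two published results.

\begin{theorem}[\cite{ABNNR92}]\label{thm:ecc}
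For every $\gamma>0$ there are an integer $s$ and a polynomial-time constructible family of $\F_2$-linear codes $\bits^k\to(\bits^s)^n$, with $n=\Theta_\gamma(k)$, in which the encodings of distinct messages agree in fewer than $\gamma n$ coordinates.
\end{theorem}

\begin{theorem}[\cite{GS99}]\label{thm:gs}
Given $p$ distinct points of $\F^2$ and an integer $d\ge1$, one can find all polynomials of degree at most $d$ whose graphs contain more than $\sqrt{dp}$ of the points, in time polynomial in $p$ and $|\F|$.
\end{theorem}

The code for our side channel follows by a routine concatenation. It will matter that its list size does not depend on its length.

\begin{lemma}\label{lem:mark}
There are integer constants $L$ and $c$ with the following property. For $b\in\{m,qm\}$, every $\lambda\ge1$ and every $N\ge c\lambda$, there is a code $\Mark_b:\bits^\lambda\to[b]^N$ such that, given at least $\delta N$ coordinates and one forbidden value for each, at most $L$ messages have encodings that avoid all the forbidden values. Encoding, and finding these messages, take time polynomial in $N$.
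\end{lemma}

\begin{proof}
Choose a constant $\ell$ with $b(1-1/b)^{\ell+1}\le4^{-4m}$ for both values of $b$, and set $L=8\ell m$. Let $h=\lceil\log N\rceil$, $\F=\F_{2^h}$, $n_{\rm in}=(\ell+2)h$, $n_{\rm out}=\lfloor N/n_{\rm in}\rfloor$ and $d=\lceil\lambda/h\rceil$. For a large enough constant $c$, the assumption $N\ge c\lambda$ makes both $h/N$ and $\lambda/N$ small enough that
\[
n_{\rm in}\le\frac{\delta N}{2}
\qquad\text{and}\qquad
\frac d{n_{\rm out}}\le\frac{2(\ell+2)(\lambda+h)}N\le\frac{\ell}{L^2}.
\]

Take a uniformly random inner code $\F\to[b]^{n_{\rm in}}$. Call a coordinate \emph{bad} for a set of $\ell+1$ field elements if their encodings miss some value of $[b]$ there. A fixed set has at least $\delta n_{\rm in}/4$ bad coordinates with probability at most $2^{n_{\rm in}}(4^{-4m})^{\delta n_{\rm in}/4}=2^{-n_{\rm in}}$. There are fewer than $2^{n_{\rm in}}$ sets, so for some inner code every set has fewer than $\delta n_{\rm in}/4$ bad coordinates. As the number of sets is polynomial in $N$, the method of conditional expectations finds such a code in polynomial time. For this code, forbidden values in at least $\delta n_{\rm in}/4$ coordinates leave at most $\ell$ field elements.

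To encode a message, view it as a polynomial over $\F$ of degree less than $d$. Evaluate it at $n_{\rm out}$ distinct points, apply the inner code to each value, and pad to length $N$.

Now suppose that $\delta N$ coordinates have forbidden values. At most $\delta N/2$ of them lie in the padding. At most $\delta N/4$ lie in inner blocks that contain fewer than $\delta n_{\rm in}/4$ of them. Hence at least $\delta n_{\rm out}/4$ inner blocks contain $\delta n_{\rm in}/4$ or more, and each of these blocks leaves at most $\ell$ field elements. We obtain a set of at most $\ell n_{\rm out}$ points of $\F^2$, of which every consistent polynomial passes through at least $\delta n_{\rm out}/4$.

Distinct polynomials share fewer than $d$ points. So $L+1$ consistent polynomials would cover at least
\[
(L+1)\frac{\delta n_{\rm out}}4-\binom{L+1}2d>2\ell n_{\rm out}-\ell n_{\rm out}
\]
of the points, which is impossible. Finally, $\sqrt{d\ell n_{\rm out}}\le\delta n_{\rm out}/8$, so Theorem~\ref{thm:gs} finds a list containing all the consistent polynomials, and we check each one.
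\end{proof}

\subsection{Separating Indices}

We need a variant of~\cite[Lemma 3.4]{GGZ23} whose indices do not change when the strings grow.

\begin{definition}[$\Sep$]
For a set $S$ of binary strings of equal length, $\Sep(S)$ is the set of indices $i$ such that some two strings of $S$ differ for the first time at position $i$.
\end{definition}

Clearly $|\Sep(S)|\le|S|^2$. Also, if two strings first differ at $i$, then so do any extensions of them.

\section{The Echo Game}

\subsection{Protocol}

We state the game in terms of \emph{tokens}. A token is an element of $\Zq$, and it is either \emph{heard} correctly or lost, as the adversary chooses. We will specify later how tokens are sent over the channel.

\begin{protocol}{The Echo Game}\label{prot:echo}
Alice has a \emph{level} $z\in\{0,\dots,D-1\}$. Let $K=2(mq)^2$, and let $W$ be a positive multiple of $mqK^D$. The game has $W$ steps. In each step Bob sends a token, and then Alice sends a token.

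\medskip\noindent\textbf{Bob's tokens:} Bob sends the most recent token he has heard from Alice, or $0$ if he has heard none. A step is a \emph{surprise} if in it he hears a token different from the one he has just sent.

\medskip\noindent\textbf{Alice's tokens:} Alice divides the steps into $K^z$ consecutive \emph{epochs} of equal length, and each epoch into $mq$ consecutive \emph{slots} of equal length.
\begin{itemize}[itemsep=0ex]
\item While she has heard no token in the current epoch, she sends $i\bmod q$ during slot $i$.
\item When she hears her first token $a$ of the epoch, she sends $a+1$ in that step and in all remaining steps of the epoch.
\end{itemize}

\noindent\textbf{Bob's estimate:} If there were $S$ surprises, Bob's estimate $\hat z$ is the least integer $j\ge0$ with $S\le(mq+1)K^j$.
\end{protocol}

\subsection{Analysis}

Let $\alpha$ be the fraction of Alice's tokens that Bob hears, and $\beta$ the fraction of Bob's tokens that Alice hears. The \emph{score} of the game is $q\alpha+\beta$. We define the score of an epoch in the same way.

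\begin{theorem}\label{thm:echo}
In every execution of Protocol~\ref{prot:echo}:
\begin{enumerate}[label=(\roman*),itemsep=0ex]
\item $\hat z\le z$;
\item if the score is at least $1+2\delta$, then $\hat z=z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Each epoch splits into at most $mq+1$ intervals on which Alice's token is constant. Such an interval contains at most one surprise, since after a surprise Bob is sending the same token as Alice. Thus $S\le(mq+1)K^z$, which proves (i).

For (ii), consider an epoch of length $E$ that has no surprise. Bob sends a single token $a$ throughout it. Let $e$ be the number of its steps that precede the first one in which Alice hears him, with $e=E$ if she never does. Then Alice hears at most $E-e$ tokens.

Every token that Bob hears in this epoch equals $a$. Alice sends $a+1\ne a$ after the first $e$ steps. During those $e$ steps she sends $a$ in one out of every $q$ consecutive slots, and a slot has length $E/(mq)$. So Bob hears at most $e/q+E/(mq)$ tokens, and the score of the epoch is at most
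\[
\frac1E\left(q\left(\frac eq+\frac E{mq}\right)+E-e\right)=1+\delta .
\]

Every epoch has score at most $q+1$. If a fraction $f$ of the epochs contain a surprise, the score of the game is therefore at most $1+\delta+qf$. A score of at least $1+2\delta$ forces $f\ge1/(mq)$, and then
\[
S\ge\frac{K^z}{mq}=2mq\,K^{z-1}>(mq+1)K^{z-1}.
\]
Hence $\hat z\ge z$, and (i) gives equality.
\end{proof}

If we disregard length, this already answers our first question.

\begin{corollary}
There is a $q$-ary iECC resilient to a $\frac q{q+1}-\delta$ fraction of erasures.
\end{corollary}

\begin{proof}
Play one game with $D=2^k$ and $z=x$. Bob sends each token once, and Alice sends each token $q$ times. A token is heard if some copy survives. The surviving fraction of all symbols is at most $(q\alpha+\beta)/(q+1)$, so the score is at least $1+(q+1)\delta$, and $\hat z=x$.
\end{proof}

\section{Optimal iECC with Positive Rate}

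Throughout this section, $k$ is sufficiently large.

\subsection{Ingredients}

\subsubsection{Chunks and Periods}

Let $r=\log^*k+1$, and let $R$ be the least power of two with $R\ge r$. The protocol consists of $T=8mR$ \emph{chunks}. For each $j\in[r]$, we group the chunks into
\[
T_j=8m\cdot\min\{2^{r-j},R\}
\]
consecutive \emph{$j$-periods} of $T/T_j$ chunks each. The last of these numbers, $T_r=8m$, is a constant, and yet
\begin{equation}\label{eq:periods}
\sum_{j=1}^r\frac1{T_j}\le\frac\delta8\sum_{j=1}^r\left(2^{j-r}+\frac1R\right)\le\frac{3\delta}8 .
\end{equation}

Take the code of Theorem~\ref{thm:ecc} with $\gamma=\delta/2$, and pad it with fewer than $T$ zero symbols so that $T$ divides its length. This gives a linear code $\ECC:\bits^k\to(\bits^s)^n$, with $s$ constant and $n=\Theta(k)$, in which distinct codewords agree in fewer than $\delta n$ coordinates. Put $G=n/T$ and split
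\[
\ECC(x)=X_1\|\cdots\|X_T,\qquad X_t\in(\bits^s)^G .
\]
For another input $y$, we write $Y_1,\dots,Y_T$ for the pieces of $\ECC(y)$.

\subsubsection{Names}

Alice keeps binary strings $\nu_0,\nu_1,\dots,\nu_r$, which we call her \emph{names}. The name $\nu_0$ is $\ECC(x)$, viewed as a string of $\kappa_0=sn$ bits. For $j\ge1$, the name $\nu_j$ starts out empty, and Alice appends one \emph{entry} to it at the end of each $j$-period.

An entry of $\nu_j$ consists of $P_j$ fields, where $P_1=TL^3$ and $P_j=L^3$ for $j\ge2$. Here $L$ is the constant of Lemma~\ref{lem:mark}. Each field has $\lceil\log(2\kappa_{j-1}+1)\rceil$ bits, and represents either a blank or a pair $(i,v)\in[\kappa_{j-1}]\times\bits$. The final length of $\nu_j$ is thus
\[
\kappa_j=T_jP_j\lceil\log(2\kappa_{j-1}+1)\rceil .
\]
We write $\nu_j^t$ for the value of $\nu_j$ at the start of chunk $t$. Its length depends only on $j$ and $t$. For any string $\mu_j$ of at least that length, $\mu_j^t$ denotes its prefix of that length.

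\begin{definition}[Truthful]
A sequence of names $\mu_0,\dots,\mu_r$ is \emph{truthful} if, for every $j\in[r]$, every pair $(i,v)$ in every entry of $\mu_j$ satisfies $i\le|\mu_{j-1}|$ and $\mu_{j-1}[i]=v$.
\end{definition}

\begin{lemma}\label{lem:lengths}
We have $\kappa_j\le\log^2k$ for all $j\in[r]$, and $\kappa_r$ is bounded by a constant.
\end{lemma}

\begin{proof}
Since $T_jP_j=O((\log^*k)^2)$ and $\kappa_0=O(k)$, the first claim follows by induction on $j$.

For the second claim, put $C=24mL^3$. Every $\kappa_j$ is at least $4$, so $\lceil\log(2\kappa_{j-1}+1)\rceil\le3\log\kappa_{j-1}$ and
\[
\kappa_j\le C\,2^{r-j}\log\kappa_{j-1}\qquad(2\le j\le r).
\]
Choose a constant $A\ge1$ with $A\ge C(\log A+3)$. Let $h_0=k$ and $h_j=\max\{1,\log h_{j-1}\}$. We show by induction that $\kappa_j\le A\,4^{r-j}h_{j-1}$ for all $j\in[r]$. For $j=1$, this follows from $\kappa_1\le k$. For $j\ge2$, the induction hypothesis gives
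\[
\log\kappa_{j-1}\le\log A+2(r-j)+2+h_{j-1}\le(\log A+3)\,2^{r-j}h_{j-1},
\]
and so $\kappa_j\le C(\log A+3)4^{r-j}h_{j-1}\le A\,4^{r-j}h_{j-1}$. Finally $h_{r-1}=1$, so $\kappa_r\le A$.
\end{proof}

Our echo games will have $D=2^{\kappa_r+s}$ levels and $W=2cs\cdot mqK^D$ steps, where $c$ is the constant of Lemma~\ref{lem:mark}. By Lemma~\ref{lem:lengths}, both numbers are bounded by constants.

For a string $\mu$ of at most $\kappa_r$ bits and a symbol $\sigma\in\bits^s$, let $z(\mu,\sigma)$ be the level with binary expansion $\mu\|0^{\kappa_r-|\mu|}\|\sigma$. Levels with different symbols $\sigma$ are different. If $|\mu|=|\nu|$ and $\mu<\nu$ lexicographically, then $z(\mu,\sigma)<z(\nu,\sigma')$ for all $\sigma$ and $\sigma'$.

\subsubsection{Marked Tokens}

Each token is sent as a block of $b$ symbols, where $b=m$ for Bob and $b=qm$ for Alice. The token $a$ with \emph{mark} $p\in[b]$ is the block that has $a+1$ in position $p$ and $a$ everywhere else.

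A token counts as heard if at least three symbols of its block survive. In that case the receiver recovers $a$ as the majority of the surviving symbols. The receiver also takes the first surviving position that holds $a$ as a \emph{forbidden value} for the mark. The true mark is never the forbidden value.

\subsection{Statement of the Protocol}

\begin{protocol}{iECC for Erasures}\label{prot:main}
Bob keeps sets of indices $I_0,\dots,I_{r-1}$. Alice keeps her names and sets of indices $J_0,\dots,J_{r-1}$. All the sets start out empty. Each chunk $t\in[T]$ proceeds as follows.

\medskip\noindent\textbf{Payloads:} Alice's \emph{payload} is $(X_t,\nu_1^t,\dots,\nu_r^t)$. Bob's payload is $(I_0,\dots,I_{r-1})$, where $I_j\subseteq[\kappa_j]$. It is written in a fixed format with room for $TL^2$ indices in $I_0$ and $L^2$ indices in each other set. Each party pads its payload to $2sG$ bits and encodes it into $GW$ marks, Alice with $\Mark_{qm}$ and Bob with $\Mark_m$.

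\medskip\noindent\textbf{Games:} The parties play $G$ fresh echo games in parallel. In each of the $W$ steps, Bob sends his $G$ tokens and then Alice sends hers. Alice's level in game $g$ is $z(\nu_r^t,X_t[g])$, and Bob's estimate of it is denoted $\hat z_{t,g}$. The $i$'th token that a party sends in the chunk carries that party's $i$'th mark.

\medskip\noindent\textbf{List decoding:} A party \emph{decodes} the chunk if it hears at least $\delta GW$ tokens in it. It then applies Lemma~\ref{lem:mark} to the forbidden values and discards any string that does not have the format of a payload. This leaves a list of at most $L$ payloads, which includes the one that was sent.

\medskip\noindent\textbf{Bob's update:} If Bob decodes the chunk, let $\mathcal L_t$ be his list. Let $S_0$ be the set of first components of its payloads, viewed as bit strings, and let $S_j$ be the set of their $j$'th names.
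\begin{itemize}[itemsep=0ex]
\item He \emph{adds} to $I_0$ the indices $(t-1)sG+i$ for $i\in\Sep(S_0)$.
\item For $1\le j<r$, he \emph{replaces} $I_j$ by $\Sep(S_j)$.
\end{itemize}

\noindent\textbf{Alice's update:} If Alice decodes the chunk, she replaces each $J_j$ by the union of the sets $I_j$ over the payloads on her list. Then, whether or not she decoded, for $j=1,\dots,r$ in turn: if chunk $t$ ends a $j$-period, she appends to $\nu_j$ an entry consisting of the pairs
\[
\{(i,\nu_{j-1}[i]) : i\in J_{j-1},\ i\le|\nu_{j-1}|\}.
\]

\noindent\textbf{Bob's output, after the last chunk:} If Bob decoded fewer than $\delta T$ chunks, he outputs $0^k$. Otherwise, let $t^*$ be the last chunk he decoded. Call a game \emph{clear} if he heard at least a $(1+2\delta)/q$ fraction of Alice's tokens in it. A \emph{candidate} is a tuple $(y,\mu_1,\dots,\mu_r)$, with $y\in\bits^k$ and $|\mu_j|=|\nu_j^{t^*}|$, such that:
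\begin{enumerate}[label=(\alph*),itemsep=0ex]
\item the sequence $\mu_0=\ECC(y),\mu_1,\dots,\mu_r$ is truthful;
\item $(Y_t,\mu_1^t,\dots,\mu_r^t)\in\mathcal L_t$ for every chunk $t$ that he decoded;
\item $\hat z_{t,g}\le z(\mu_r^t,Y_t[g])$ for every game $g$ of every chunk $t$ that he decoded, with equality if the game is clear.
\end{enumerate}
Bob picks a candidate whose $\mu_r$ is lexicographically smallest, and outputs its $y$.
\end{protocol}

Bob's sets always fit the format of his payload. That format ensures $|J_{j-1}|\le P_j$, so Alice's entries fit too.

\subsection{Analysis}

\begin{theorem}\label{thm:main}
Protocol~\ref{prot:main} is resilient to a $\frac q{q+1}-6\delta$ fraction of erasures. It has length $O(k)$ and $O(\log^*k)$ rounds, and both parties run in polynomial time.
\end{theorem}

Taking $m\ge6/\epsilon$ gives the constructions in Theorems~\ref{thm:binary} and~\ref{thm:qary}. The proof has three parts. Section~\ref{sec:complexity} verifies the complexity bounds. Section~\ref{sec:names} shows that a wrong candidate cannot share Alice's last name for long while both parties are decoding. Section~\ref{sec:resilience} deduces the resilience.

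\subsubsection{Communication and Computational Complexity}\label{sec:complexity}

\begin{lemma}\label{lem:complexity}
Protocol~\ref{prot:main} is well defined, has length $O(k)$ and $O(\log^*k)$ rounds, and runs in polynomial time.
\end{lemma}

\begin{proof}
We have $T=\Theta(\log^*k)$ and $G=\Theta(k/\log^*k)$. By Lemma~\ref{lem:lengths}, Alice's payload has $sG+O(\log^3k)$ bits and Bob's has $O(\log^3k)$ bits, so both fit into $\lambda=2sG$ bits. Since $GW\ge c\lambda$, Lemma~\ref{lem:mark} applies with $N=GW$.

There are $TG=n$ games, each using $W(q+1)m=O(1)$ symbols, so the length is $O(k)$. The number of rounds is $2WT=O(\log^*k)$.

Everything before Bob's output takes polynomial time by Theorem~\ref{thm:ecc} and Lemma~\ref{lem:mark}. To find all the candidates, Bob tries each of the at most $L^T=2^{O(\log^*k)}$ ways to choose one payload from each of his lists. The choice in chunk $t^*$ gives $\mu_1,\dots,\mu_r$. The choices together prescribe at least $\delta n$ symbols of $\ECC(y)$. At most one $y$ matches these symbols, and Gaussian elimination finds it. Bob then checks (a)--(c) directly.
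\end{proof}

\subsubsection{Separation of Names}\label{sec:names}

Call a chunk \emph{live} if both parties decode it. No live chunk comes after $t^*$.

\begin{lemma}\label{lem:separation}
Let $(y,\mu_1,\dots,\mu_r)$ be a candidate with $y\ne x$. Then at most $2\delta T$ live chunks $t$ satisfy $\mu_r^t=\nu_r^t$.
\end{lemma}

\begin{proof}
For $j\in[r]$, let $U_j$ be the set of live chunks $t$ with $\mu_j^t=\nu_j^t$. Let $U_0$ be the set of live chunks that precede the first live chunk $t$ with $Y_t\ne X_t$, or the set of all live chunks if there is no such $t$. Each of $U_0,\dots,U_r$ is an initial segment of the live chunks. The distance of $\ECC$ gives $|U_0|\le\delta T$. We claim that
\begin{equation}\label{eq:step}
|U_j|\le|U_{j-1}|+1+T/T_j\qquad\text{for all }j\in[r].
\end{equation}
This is immediate if fewer than two live chunks lie outside $U_{j-1}$. Otherwise, let $u<v$ be the first two that do.

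We first find an index $i$ such that $\mu_{j-1}[i]\ne\nu_{j-1}[i]$, and such that $i\in I_{j-1}$ in Bob's payload in every chunk after $u$.
\begin{itemize}
\item Suppose that $j=1$. Then $X_u\ne Y_u$. Both are first components of payloads in $\mathcal L_u$, the former because it was sent and the latter by (b). So at the end of chunk $u$, Bob adds to $I_0$ an index $i$ at which $\nu_0$ and $\mu_0$ differ. He never removes it.
\item Suppose that $j\ge2$. Let $i$ be the first position at which $\nu_{j-1}^u$ and $\mu_{j-1}^u$ differ. For every chunk $t\ge u$ that Bob decodes, both $\nu_{j-1}^t$ and $\mu_{j-1}^t$ occur in $\mathcal L_t$, and they still first differ at $i$. So each of his updates from chunk $u$ onwards puts $i$ in $I_{j-1}$.
\end{itemize}
In both cases, position $i$ of $\nu_{j-1}$ is already written at the start of chunk $u$.

Let $w$ be the last chunk of the $j$-period containing $v$. Alice decodes chunk $v$, so at the end of chunk $w$ her most recent list comes from a chunk after $u$. That list contains Bob's true payload, so $i\in J_{j-1}$. The entry that she appends to $\nu_j$ at this time therefore contains the pair $(i,\nu_{j-1}[i])$.

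Now let $t>w$ be live. The string $\nu_j^t$ includes this entry. By (a), no entry of $\mu_j^t$ contains the pair $(i,\nu_{j-1}[i])$. Hence $\mu_j^t\ne\nu_j^t$, that is, $t\notin U_j$. It follows that every chunk of $U_j$ lies in $U_{j-1}$, equals $u$, or lies in the $j$-period containing $v$. This proves~\eqref{eq:step}.

Summing~\eqref{eq:step} over $j$, and using $T/T_j\ge1$ and~\eqref{eq:periods}, we get
\[
|U_r|\le\delta T+2T\sum_{j=1}^r\frac1{T_j}\le2\delta T.\qedhere
\]
\end{proof}

\subsubsection{Analysis of Erasure Resilience}\label{sec:resilience}

Let $\Phi_t$ be the average score of the $G$ games of chunk $t$, and let $\Phi=\frac1T\sum_t\Phi_t$. We show that $\Phi$ is large if the adversary keeps to her budget, and small if Bob can be misled.

\begin{lemma}\label{lem:large}
If at most a $\frac q{q+1}-6\delta$ fraction of the symbols are erased, then $\Phi\ge1+(6q+2)\delta$, and Bob decodes at least $\delta T$ chunks.
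\end{lemma}

\begin{proof}
One step of one game uses $(q+1)m$ symbols. A heard token has at most $qm$ surviving symbols if it is Alice's, and at most $m$ if it is Bob's. A lost token has at most two. Averaging over all steps of all games gives
\[
(q+1)m\left(\frac1{q+1}+6\delta\right)\le m\Phi+4,
\]
which is the first claim.

If Bob does not decode chunk $t$, then $\Phi_t\le q\delta+1$. In every chunk, $\Phi_t\le q+1$. If he decoded fewer than $\delta T$ chunks, we would therefore have $\Phi\le1+2q\delta$, contradicting the first claim.
\end{proof}

\begin{lemma}\label{lem:small}
If some candidate $(y,\mu_1,\dots,\mu_r)$ has $y\ne x$ and $\mu_r\le\nu_r^{t^*}$ lexicographically, then $\Phi\le1+(4q+3)\delta$.
\end{lemma}

\begin{proof}
Let $\eta_t$ be the fraction of $g\in[G]$ with $X_t[g]=Y_t[g]$. By the distance of $\ECC$, the average of the $\eta_t$ is less than $\delta$. We bound $\Phi_t$ in four cases.

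\medskip\noindent\emph{Case 1: Bob does not decode chunk $t$.} As above, $\Phi_t\le1+q\delta$.

\medskip\noindent\emph{Case 2: Bob decodes chunk $t$, and Alice does not.} A clear game $g$ has score at least $1+2\delta$. By Theorem~\ref{thm:echo}(ii) and condition (c),
\[
z(\nu_r^t,X_t[g])=\hat z_{t,g}=z(\mu_r^t,Y_t[g]),
\]
so $X_t[g]=Y_t[g]$. Thus at most an $\eta_t$ fraction of the games are clear. These have $q\alpha\le q$, and the others have $q\alpha<1+2\delta$. Since Alice does not decode, the average of $\beta$ over the games is less than $\delta$. Hence $\Phi_t\le1+3\delta+q\eta_t$.

\medskip\noindent\emph{Case 3: Chunk $t$ is live and $\mu_r^t\ne\nu_r^t$.} These strings are prefixes, of equal length, of $\mu_r$ and $\nu_r^{t^*}$. Since $\mu_r\le\nu_r^{t^*}$, we get $\mu_r^t<\nu_r^t$. By (c), every game $g$ of the chunk has
\[
\hat z_{t,g}\le z(\mu_r^t,Y_t[g])<z(\nu_r^t,X_t[g]).
\]
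All of Bob's estimates in this chunk are thus too low, and Theorem~\ref{thm:echo}(ii) gives $\Phi_t<1+2\delta$.

\medskip\noindent\emph{Case 4: Chunk $t$ is live and $\mu_r^t=\nu_r^t$.} Here we use $\Phi_t\le1+q$. By Lemma~\ref{lem:separation}, there are at most $2\delta T$ such chunks.

\medskip
In the first three cases, $\Phi_t\le1+(q+3)\delta+q\eta_t$. Averaging over all chunks,
\[
\Phi\le1+(q+3)\delta+q\delta+2q\delta=1+(4q+3)\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The complexity bounds are Lemma~\ref{lem:complexity}. Suppose that at most a $\frac q{q+1}-6\delta$ fraction of the symbols are erased. By Lemma~\ref{lem:large}, Bob decodes at least $\delta T$ chunks, so he searches for candidates.

The true tuple $(x,\nu_1^{t^*},\dots,\nu_r^{t^*})$ is a candidate. It satisfies (a) because Alice records only bits of her own names, and these bits never change. It satisfies (b) because each of Bob's lists contains the payload that was sent. It satisfies (c) by Theorem~\ref{thm:echo}.

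Consequently, the candidate that Bob picks has $\mu_r\le\nu_r^{t^*}$. If it had $y\ne x$, then Lemmas~\ref{lem:large} and~\ref{lem:small} would give $6q+2\le4q+3$, which is false for $q\ge2$. So Bob outputs $x$.
\end{proof}

\appendix
\section{Optimality of $\frac q{q+1}$ Erasure Resilience}\label{app:upper}

The following bound is due to~\cite{GKZ22} for $q=2$. It completes the proof of Theorem~\ref{thm:qary}.

\begin{theorem}
For every deterministic $q$-ary protocol of length $N$ with a fixed speaking order and inputs in $\bits^k$, there are two inputs that the adversary can make indistinguishable to Bob using at most $\left(\frac q{q+1}+\frac1{2^k-1}\right)N$ erasures.
\end{theorem}

\begin{proof}
Suppose that Alice sends $N_A$ symbols. If $N_A\le\frac q{q+1}N$, the adversary erases all of them.

Otherwise, she erases all of Bob's symbols, so that Alice's transmission depends only on her input. This gives $M=2^k$ words of length $N_A$. Each coordinate distinguishes at most $(1-\frac1q)M^2/2$ unordered pairs of these words. So some two inputs have words at Hamming distance at most $(1-\frac1q)\frac M{M-1}N_A$. The adversary erases the coordinates where these two words differ, and Bob's view is then the same on both inputs. The total number of erasures is at most
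\[
N-N_A+\left(1-\frac1q\right)N_A+\frac N{M-1}
= N-\frac{N_A}{q}+\frac N{M-1}
\le\left(\frac q{q+1}+\frac1{2^k-1}\right)N.\qedhere
\]
\end{proof}

\end{document}
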